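\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{leftmargin=*,label=(\arabic*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{quest}{Question}
\newtheorem*{warn}{Warning}
\newtheorem*{convs}{Conventions}

\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Pn}{Pn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\K}{\mathrm{K}}
\newcommand{\GW}{\mathrm{GW}}
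\newcommand{\LL}{\mathrm{L}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TCR}{\mathrm{TCR}}
\newcommand{\TRR}{\mathrm{TRR}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm p}_\infty}
\newcommand{\C}{\mathcal C}
\newcommand{\QF}{\mathcal Q}
\newcommand{\rD}{\mathrm D}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\sR}{\mathsf R}
\newcommand{\sF}{\mathsf F}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\Rf}{\mathrm{Ref}}
\newcommand{\tE}{\widetilde E}
\newcommand{\umap}{\underline{\mathrm{map}}}

\title{The Homotopy Limit Problem in Hermitian K-Theory\\ at Higher Chromatic Heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomason's homotopy limit problem asks whether symmetric Grothendieck--Witt theory agrees $2$-adically with the homotopy fixed points of the duality on algebraic $\K$-theory. We show that it does for Lubin--Tate spectra of every height, for $\mathrm{KO}$ and $\mathrm{KU}$, and for their connective covers. We also show that it does not for $\tmf$. The positive results come from a theorem on regular ring spectra $R$ whose Tate-valued Frobenius $R\to R^{tC_2}$ is of finite type modulo $2$. Its proof reduces the problem to a Segal conjecture for the Klein four-group acting on real topological Hochschild homology. We construct the real cyclotomic trace that this requires.
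\end{abstract}

\tableofcontents

\section{Introduction}

A duality on a stable $\infty$-category acts on its algebraic $\K$-theory, and every non-degenerate symmetric form determines a homotopy fixed point. An $\mathbf E_1$-ring $R$ with anti-involution therefore has a comparison map
\begin{equation}\label{eq:hlp}
\GW^s(R)\longrightarrow \K(R)^{hC_2}.
\end{equation}

\begin{defn}
We say that $R$ has the \emph{homotopy limit property} if \eqref{eq:hlp} is an equivalence modulo $2$.
\end{defn}

Thomason \cite{Tho83} asked which rings have this property. For fields and schemes with $2$ invertible, and with bounded virtual cohomological dimension, it was established in \cite{HKO11,BKSO15}. For Dedekind rings in number fields it was established in \cite{CDHIII}. All of these examples have chromatic height at most $0$.

\begin{quest}
Do the basic ring spectra of positive height have the homotopy limit property?
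\end{quest}

Building on work of Land \cite{Lan22}, Levin \cite{Lev25} proved that $L_{T(n+1)}\GW\simeq (L_{T(n+1)}\K)^{hC_2}$ for $T(n+1)$-acyclic rings. The reason is that $\LL$-theory vanishes at that height, so the result leaves open what happens at the heights where $\LL$-theory is non-zero. Angelini-Knoll, Kong and Quigley \cite{AKKQ25} proved a Real Segal conjecture and a Lichtenbaum--Quillen theorem for the Real syntomic cohomology of $\mathrm{BP}_{\mathbb R}\langle n\rangle$ with $n\le 2$. In this article we treat the map \eqref{eq:hlp} itself, without any chromatic localisation.

\subsection{Recollections}

We use the language of \cite{CDHI,CDHII}. A Poincar\'e category $(\C,\QF)$ has a duality $\rD$ and a linear part $\Lambda$, and $\QF^q$ and $\QF^s$ denote the quadratic and symmetric structures with duality $\rD$. The space $\Pn$ of Poincar\'e objects is corepresented by the Poincar\'e category $\bS^u$ of finite spectra.

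A reduced functor $\mathcal F\colon\Catp\to\mathrm{Sp}$ is \emph{additive} if it takes split Poincar\'e--Verdier sequences to fibre sequences. It is \emph{bordism invariant} if it also vanishes on hyperbolic categories, and then $\mathcal F(\C,\QF^{[1]})\simeq\Sigma\mathcal F(\C,\QF)$. For additive $\mathcal F$, the spectrum $\mathcal F^{\mathrm{hyp}}=\mathcal F(\Hyp(-))$ has a $C_2$-action, and by \cite[\S3.6]{CDHII} both
\[
\mathcal F^{\mathrm{bord}}=\cofib\big(\mathcal F^{\mathrm{hyp}}_{hC_2}\to\mathcal F\big),\qquad
\zeta\mathcal F=\fib\big(\mathcal F\to(\mathcal F^{\mathrm{hyp}})^{hC_2}\big)\simeq\fib\big(\mathcal F^{\mathrm{bord}}\to(\mathcal F^{\mathrm{hyp}})^{tC_2}\big)
\]
are bordism invariant. The functor $\GW$ is the initial additive functor under $\Sigma^\infty_+\Pn$. It takes all Poincar\'e--Verdier sequences to fibre sequences, and $\GW^{\mathrm{hyp}}=\K$ and $\GW^{\mathrm{bord}}=\LL$ \cite[\S4]{CDHII}. Thus the fibre of \eqref{eq:hlp} is $\zeta\GW(R)$, where $R$ stands for $(\Perf(R),\QF^s)$.

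The linear part of this Poincar\'e category is $R^{tC_2}$, on which $R$ acts through the Tate diagonal. \emph{We always use this module structure.} For an $\mathbf E_\infty$-ring with trivial involution it comes from the Tate-valued Frobenius $\varphi\colon R\to R^{tC_2}$.

The following is a restrictive form of the notion of regularity in \cite{BL14}.

\begin{defn}\label{def:regular}
A connective $\mathbf E_1$-ring $R$ with anti-involution is \emph{regular} if the following hold.
\begin{enumerate}
\item The ring $\pi_0R$ is a subring of $\bZ_{(2)}$, or is $W(k)[[u_1,\dots,u_d]]$ or $k[[u_1,\dots,u_d]]$ for a perfect field $k$ of characteristic $2$.
\item The ring $\pi_0R$ is central in $\pi_*R$ and fixed by the involution, and each $\pi_iR$ is finitely generated over it.
\item The $R$-module $\pi_0R/2$ is perfect.
\end{enumerate}
\end{defn}

\subsection{Main Results}

In the first two theorems the involution is trivial.

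\begin{thmx}\label{thm:A}
Let $E_n$ be a Lubin--Tate spectrum of any height $n\geq1$ over a perfect field of characteristic $2$. Then $E_n$, $\mathrm{KO}$ and $\mathrm{KU}$ have the homotopy limit property, and so do their connective covers.
\end{thmx}

Equivalently, $\LL^s(R)\to\K(R)^{tC_2}$ is a $2$-adic equivalence for these rings. One might expect the same for topological modular forms, but this is false.

\begin{thmx}\label{thm:B}
For $R=\tmf$ and $R=\tmf_1(3)$, the map \eqref{eq:hlp} is not a $K(1)$-local equivalence at the prime $2$. In particular these rings do not have the homotopy limit property. The map does become an equivalence after tensoring with any finite $2$-local spectrum of type at least $2$.
\end{thmx}

What separates $E_2$ from $\tmf$ is a finiteness property of the Frobenius. Call a finite spectrum \emph{torsion} if it is killed by a power of $2$.

\begin{thmx}\label{thm:C}
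Let $R$ be regular and let $F$ be a finite torsion spectrum. Suppose that each $\pi_i(F\otimes R^{tC_2})$ is a finitely generated $\pi_0R$-module. Then \eqref{eq:hlp} is an equivalence after tensoring with $F$.
\end{thmx}

The link with equivariant homotopy theory is the next theorem. For a genuine $G$-spectrum $X$ put $Z_G(X)=\umap(\tE\mathcal P,X)^G$, where $\mathcal P$ is the family of proper subgroups. The $2$-adic vanishing of $Z_G(\bS)$ is Carlsson's inductive form of the Segal conjecture \cite{Car84}. For $G=C_2$ we write
\[
\zeta X=Z_{C_2}(X)\simeq\fib(X^{C_2}\to X^{hC_2})\simeq\fib(\Phi X\to X^{tC_2}),
\]
and we call $X$ \emph{Borel} if $\zeta X=0$. Let $V\subset O(2)$ be the Klein four-group.

\begin{thmx}\label{thm:D}
Let $X$ be a real cyclotomic spectrum whose underlying spectrum is bounded below. Then $\zeta\TRR(X)$ is bounded above if and only if $Z_V(X)$ is. More precisely, if $Z_V(X)$ is $d$-truncated, then $\zeta\TRR(X)$ and $\zeta\TCR(X)$ are $(d+1)$-truncated. In particular, if $Z_V(X)=0$ then $\TCR(X)$ is Borel.
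\end{thmx}

The idea of comparing $\LL$-theory with $\TC$ goes back to Weiss, Williams and Rognes; see the introduction of \cite{DMP24}. The real cyclotomic trace, and the identification of $\Phi\TCR$ with normal $\LL$-theory conjectured by Nikolaus, have been announced by Harpaz, Nikolaus and Shah \cite{HNS}. We claim no priority for these statements. Since that work has not appeared, we prove what we need of it in Section~\ref{sec:trace} and Appendix~\ref{app}.

\begin{warn}
Theorem~\ref{thm:B} shows that the finiteness hypothesis in Theorem~\ref{thm:C} cannot be dropped. We do not prove that it is necessary for every regular ring.
\end{warn}

\begin{convs}
Categories are $\infty$-categories and $\K$-theory is connective. All cyclotomic notions are $2$-typical. A spectrum is \emph{$d$-truncated} if its homotopy groups vanish above degree $d$. A module is \emph{torsion} if its homotopy groups are $2$-power torsion.

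Homotopy orbits for a finite group commute with limits of uniformly bounded below towers. Hence $\Phi$ commutes with the limit of a tower of $C_2$-spectra whose underlying spectra are uniformly bounded below. For any finite $G$, all $\Phi^H$ commute with the limit of a tower of $G$-spectra whose geometric fixed points are uniformly bounded below. We use these facts without comment.
\end{convs}

\section{Hermitian Trace Methods}\label{sec:trace}

\subsection{Real Cyclotomic Spectra}

Fix a reflection subgroup $C\subset O(2)$. Put $G_n=\mu_{2^n}\rtimes C$ and $\mu=\mu_2$. Then $G_1=V$, and we call its other reflection subgroup $C'$. Let $\Rot$ be the family of rotation subgroups. Let $\Rf$ be the family of subgroups not containing $\mu$; it consists of the trivial group and the reflection subgroups. For $n\geq1$ the normaliser in $G_n$ of a reflection subgroup is a Klein four-group.

A \emph{real cyclotomic spectrum} is a compatible family $X$ of genuine $G_n$-spectra with an equivalence $\Phi^\mu X\simeq X$ \cite{DMP24,QS21}. Write $X^e$ for the underlying spectrum and $X^\phi=\Phi^CX$. Real cyclotomic spectra form a cocomplete stable category, and these two functors preserve colimits and are jointly conservative. The $C_2$-spectra $X^{\mu_{2^n}}$ are related by restriction and Frobenius maps $\sR$ and $\sF$, and
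\[
\TRR(X)=\lim_{\sR}X^{\mu_{2^n}},\qquad \TCR(X)=\fib\big(1-\sF\colon\TRR(X)\to\TRR(X)\big).
\]
The spectrum $X^\phi$ is a genuine spectrum for $V/C\cong\mu$. Put
\[
T(X)=\fib\big(r-f\colon (X^\phi)^\mu\to X^\phi\big),
\]
where $f$ forgets the fixed points and $r$ is the map to $\Phi^\mu X^\phi\simeq X^\phi$. The next result is due to Dotto, Moi and Patchkoria \cite{DMP24} when $X^\phi$ is also bounded below.

\begin{lem}\label{lem:dmp}
There is a natural map $\Phi\TCR(X)\to T(X)$. It is an equivalence if $X^e$ is bounded below.
\end{lem}

\begin{proof}
Let $\mathcal F_n$ be the family of subgroups of $G_n$ that contain no conjugate of $C$. Put
\[
J_n=(\tE\Rot\otimes X)^{G_n}=\Phi(X^{\mu_{2^n}}),\qquad S_n=(\tE\mathcal F_n\otimes X)^{G_n}.
\]
The map $\Phi\TRR(X)\to\lim_\sR J_n$ is an equivalence if $X^e$ is bounded below.

Every reflection subgroup of $G_{n-1}$ is conjugate to $C$ in $G_n$. So $\mathcal F_n$ restricts to $\Rot$ on $G_{n-1}$, and $\sF$ factors as $J_n\to S_n\to J_{n-1}$, compatibly with $\sR$. Composing these maps in the other order gives $\sF'\colon S_n\to S_{n-1}$. The fibre of $1-\sF$ on $\lim J_n$ is therefore the fibre of $1-\sF'$ on $\lim S_n$, which is
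\[
\lim_n\fib(\sR-\sF'\colon S_n\to S_{n-1}).
\]
The fibre of $\sR$ on $S_n$ is $(E\Rf_+\otimes\tE\mathcal F_n\otimes X)^{G_n}$. Only the conjugates of $C$ contribute to it, so it is $(X^\phi)_{h\mu}$. For $n\geq2$, the double coset formula shows that $\sF'$ maps this fibre by an equivalence to the corresponding fibre for $n-1$. So the displayed tower is constant. Its term for $n=1$ is $T(X)$.
\end{proof}

\subsection{Normal L-Theory and the Trace}

Let $(\C,\QF)$ be a Poincar\'e category, and regard $\Lambda$ as an object of $\Ind(\C)$. Extend the symmetric pairing $\langle y,z\rangle=\map(\rD y,z)$ to $\Ind(\C)$ by colimits. There are natural maps $\lambda\colon\QF(\rD y)\to\langle y,\Lambda\rangle$ to the linear part and $\beta\colon\QF(\rD y)\to\langle y,y\rangle$ to the bilinear part. For $y\in\C$ and $\gamma\colon y\to\Lambda$ define
\[
T(y,\gamma)=\fib\big(\lambda-\gamma_*\beta\colon\QF(\rD y)\to\langle y,\Lambda\rangle\big).
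\]
The category $\C_{/\Lambda}$ is filtered, and we set
\[
P(\C,\QF)=\langle\Lambda,\Lambda\rangle,\qquad T(\C,\QF)=\colim_{(y,\gamma)\in\C_{/\Lambda}}T(y,\gamma).
\]
Thus $T$ has a finite filtration with layers $P_{hC_2}$, $P$ and $\Sigma^{-1}P$. In particular it vanishes when $\Lambda=0$. The following is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:thr}
The real topological Hochschild homology of ring spectra with genuine anti-involution extends to a functor $\THR$ from $\Catp$ to real cyclotomic spectra. Its underlying cyclotomic spectrum is $\THH$, and there are compatible natural equivalences $\THR^\phi\simeq P$ and $T(\THR)\simeq T$. The spectrum $\THR(\Hyp\C)$ is induced from $\THH(\C)$.
\end{prop}

\begin{lem}
The functors $P$, $T$ and $\TCR$ are additive.
\end{lem}

\begin{proof}
Since $\THH$ is additive, it is enough to treat $P$. Let $\C'\xrightarrow{i}\C\xrightarrow{p}\C''$ be a Poincar\'e--Verdier sequence, and let $p^r$ be the right adjoint of $p$ on Ind-categories. The linear part $\Lambda'$ is restricted from $\Lambda$, and $\Lambda''$ is left Kan extended from it. So there is a fibre sequence $i\Lambda'\to\Lambda\to p^r\Lambda''$. We have $\langle y,p^rz\rangle\simeq\langle py,z\rangle$, which vanishes when $y$ is in the image of $i$. Hence $\langle\Lambda,i\Lambda'\rangle\simeq P(\C')$ and $\langle\Lambda,p^r\Lambda''\rangle\simeq P(\C'')$.
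\end{proof}

We have $\THR(\bS^u)=\bS$. Its unit and the universal property of $\GW$ define a transformation
\[
\mathrm{tr}\colon\GW\longrightarrow\TCR^{C_2}.
\]
By Proposition~\ref{prop:thr}, $\TCR(\Hyp\C)$ is induced from $\TC(\C)$. So $\Phi\TCR$ and $\zeta\TCR$ are bordism invariant, and $\mathrm{tr}^{\mathrm{hyp}}$ is a transformation $\K\to\TC$. It sends $[\bS]$ to $1$, so it is the cyclotomic trace by the universal property of $\K$-theory \cite{BGT13}.

The functor $\Hyp$ is both left and right adjoint to the forgetful functor to stable categories. Hence all maps, in either direction, between a bordism invariant functor and a functor of the underlying stable category are null. The two fibre sequences
\[
\TC_{hC_2}\to\TCR^{C_2}\to\Phi\TCR,\qquad \zeta\TCR\to\TCR^{C_2}\to\TC^{hC_2}
\]
therefore identify $(\TCR^{C_2})^{\mathrm{bord}}$ with $\Phi\TCR$ and $\zeta(\TCR^{C_2})$ with $\zeta\TCR$. In particular we obtain a transformation $\LL\to\Phi\TCR\to T$. The proof of the next theorem follows Weiss's theory of chain bundles \cite{Wei85}.

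\begin{thm}\label{thm:normal}
For every Poincar\'e category, $\LL(\C,\QF^q)\to\LL(\C,\QF)\to T(\C,\QF)$ is a fibre sequence.
\end{thm}

\begin{proof}
Let $N$ be the cofibre of the first map. Since $T$ vanishes on quadratic structures, we obtain $\tau\colon N\to T$. Both functors are bordism invariant, so by shifting it suffices to show that $\tau$ is bijective on $\pi_0$. We first construct some natural bijection $\theta\colon\pi_0N\to\pi_0T$, and then compare it with $\tau$.

\emph{Normal objects.} Pull back $\Met(\C,\QF^{[1]})\to(\C,\QF^{[1]})$ along $(\C,(\QF^q)^{[1]})\to(\C,\QF^{[1]})$. This gives a split Poincar\'e--Verdier sequence
\[
(\C,\QF)\longrightarrow\C^+\longrightarrow(\C,(\QF^q)^{[1]}).
\]
The first map induces equivalences on $N$ and $T$. The underlying category with duality of $\C^+$ is metabolic, so its quadratic $\LL$-theory vanishes. Thus $\LL(\C^+)\simeq N(\C^+)\simeq N(\C)$.

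By the algebraic Thom construction \cite[\S2.4]{CDHI}, Poincar\'e objects of $\Met(\C,\QF^{[1]})$ correspond to forms $q\in\Omega^\infty\QF(\rD y)$. The boundary of $q$ is the cofibre of $\beta(q)\colon\rD y\to y$. A quadratic refinement of the boundary is a null-homotopy of its linear part. Equivalently, it is a lift of $\lambda(q)$ along $\beta(q)^*\colon\map(y,\Lambda)\to\map(\rD y,\Lambda)$. So $\Pn(\C^+)$ is naturally the space of \emph{normal objects} in $\C$, meaning triples $(y,\gamma,t)$ with $t\in\Omega^\infty T(y,\gamma)$. Cobordisms in $\C^+$ are normal objects in the Poincar\'e category of spans $\mathrm Q_1(\C)$, because $\mathrm Q_1$ commutes with $(-)^+$.

\emph{The bijection $\theta$.} Send a normal object to the class of $t$ in $\pi_0T(\C)$. This is natural in $\C$, and therefore additive. The two face maps $\mathrm Q_1(\C)\to\C$ agree on the bordism invariant functor $T$. So we obtain a natural homomorphism $\theta\colon\pi_0N(\C)=\LL_0(\C^+)\to\pi_0T(\C)$. It is surjective because $T$ is a filtered colimit.

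Let $g\colon(y,\gamma)\to(y',\gamma')$ be a map in $\C_{/\Lambda}$, and let $w$ be the span $y\xleftarrow{=}y\xrightarrow{g}y'$. Its dual is $\rD y\leftarrow\rD y'\xrightarrow{=}\rD y'$. The linear part of $\mathrm Q_1(\C)$ takes the value $\map(y',\Lambda)$ at $w$. The quadratic functor and its linear part take the values $\QF(\rD y)$ and $\langle y,\Lambda\rangle$ at $\rD w$. Hence the first face map is an equivalence $T(w,\gamma')\simeq T(y,\gamma)$, and the second corresponds to $g_*$. This shows that $(y,\gamma,t)$ is cobordant to $(y',\gamma',g_*t)$.

If $\theta(y,\gamma,t)=0$, we can choose $g$ with $g_*t=0$. The normal object $(y',\gamma',0)$ is the pushforward of the zero object, so it is null-cobordant. Hence $\theta$ is injective.

\emph{Comparison.} Let $u\in\pi_0N(\bS^u)$ be the class of the universal Poincar\'e object. Every class in $\pi_0N(\C)\cong\LL_0(\C^+)$ is the image of $u$ under a Poincar\'e functor $\bS^u\to\C^+$. So a natural transformation $\pi_0N\to\pi_0T$ is determined by its value on $u$.

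By tom Dieck splitting, $T(\bS^u)\simeq\bS\oplus\mathbb{RP}^\infty_{-1}$, where $\mathbb{RP}^\infty_{-1}$ is the fibre of the transfer $\bS_{hC_2}\to\bS$ \cite[Theorem B]{DMP24}. The transfer is injective on $\pi_0$ and surjective on $\pi_1$, so $\pi_0T(\bS^u)\to\pi_0P(\bS^u)=\bZ$ is bijective. The class $\tau(u)$ maps to $1$ by construction. The normal object of $u$ has $y=\bS$, with $\gamma$ and $\lambda(q)$ both equivalences, so $\theta(u)$ maps to $\pm1$. Therefore $\tau=\pm\theta$.
\end{proof}

Let $\mathcal G$ be the fibre of $\mathrm{tr}$, so that $\zeta\mathcal G\to\zeta\GW\to\zeta\TCR$ is a fibre sequence.

\begin{cor}\label{cor:dgm}
For a connective ring $R$ with anti-involution, $\zeta\mathcal G(R)/2\to\zeta\mathcal G(\pi_0R)/2$ is an equivalence. If $B$ is a complete Noetherian commutative local ring with residue field $k$, then so is $\zeta\mathcal G(B)/2\to\zeta\mathcal G(k)/2$.
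\end{cor}

\begin{proof}
By Lemma~\ref{lem:dmp} and Theorem~\ref{thm:normal}, $\mathcal G^{\mathrm{bord}}(R)\simeq\LL^q(R)$ for connective $R$. Thus $\zeta\mathcal G(R)$ is the fibre of a natural map
\[
\LL^q(R)\longrightarrow\fib\big(\K(R)\to\TC(R)\big)^{tC_2}.
\]
The source is invariant under $R\to\pi_0R$ by the algebraic $\pi$-$\pi$-theorem, and under $B\to k$ by Wall's theorem; see \cite[\S1.2 and Proposition 2.3.7]{CDHIII}. Modulo $2$, the fibre of $\K\to\TC$ is invariant under the first map by \cite{DGM13} and under the second by \cite[Theorem A]{CMM21}.
\end{proof}

\section{Applications to the Homotopy Limit Problem}

The argument runs as follows.
\begin{enumerate}
\item Corollary~\ref{cor:dgm} replaces $\zeta\GW$ by $\zeta\TCR$.
\item Theorem~\ref{thm:D} replaces $\zeta\TCR$ by $Z_V(\THR)$.
\item The spectrum $Z_V(\THR(R))$ is the value at $(R,R)$ of a functor of two coefficient modules which is exact in each.
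\item Regularity reduces bounded coefficients to the case of a perfect field.
\item Finiteness of the Frobenius lets us pass to the limit along the Postnikov tower. For $\tmf$ this last step fails, and the failure is visible at height one.
\end{enumerate}

\subsection{Reduction to the Klein Four-Group}

The functor $Z_G$ preserves limits and vanishes on spectra induced from proper subgroups. In this subsection $X$ is a real cyclotomic spectrum with $X^e$ bounded below. The first lemma is related to the dihedral Tate orbit lemma of \cite{QS21}. Its proof uses the Euler class argument of May and McClure \cite{MM82}.

\begin{lem}\label{lem:euler}
For $n\geq2$ the map $\sR$ induces an equivalence $Z_{G_n}(X)\simeq Z_{G_{n-1}}(X)$.
\end{lem}

\begin{proof}
Write $G=G_n$. The group $\mu$ lies in every maximal subgroup of $G$, so $Z_G(X)\simeq Z_{G/\mu}(X^\mu)$. The fibre of the map in question is therefore $Z_G(E\Rf_+\otimes X)$. The cofibre of $EG_+\to E\Rf_+$ is a sum of spectra induced from the normalisers of reflections, and these are proper subgroups. It remains to show that
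\[
Z_G(EG_+\otimes X)\simeq\lim_j\,(S^{-j\xi}\otimes X^e)_{hG}
\]
vanishes, where $\xi$ is the sum of the three non-trivial real characters of $G$.

The right side commutes with the Postnikov limit of $X^e$, so we may assume that $X^e$ is an Eilenberg--MacLane spectrum. Two steps of the tower are then given by cap product with the Euler class $e(2\xi)\in H^6(G;\bZ)$. Two of the non-zero classes $x,y\in H^1(G;\bF_2)$ satisfy $xy=0$. Writing $b$ for the integral Bockstein, $e(2\xi)$ is divisible by $b(x)b(y)=b(xy^2)=0$. So the limit is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Suppose that $Z_V(X)$ is $d$-truncated. Put $Y=\umap(\tE\Rot,X)$, so that $Y^{G_n}=\zeta(X^{\mu_{2^n}})$. Put $Y'=\umap(E\Rf_+,Y)$.

The subgroups outside $\Rot\cup\Rf$ are the non-cyclic ones, and each is conjugate in some larger $G_N$ to a group $G_m$ with $m\geq1$. For $H\subset G_n$, the fibre of $Y^H\to Y'^H$ has a finite filtration whose layers are homotopy fixed points of spectra $Z_K(X)$ with $K$ non-cyclic. By Lemma~\ref{lem:euler} this fibre is $d$-truncated. Hence $\pi_iY^H\cong\pi_iY'^H$ for $i>d+1$. This step is the analogue of Tsalidis's theorem \cite{Tsa98}.

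We have $Y'=\umap(E\Rf_+\otimes\tE\Rot,X)$. As a $G_n$-spectrum, $E\Rf_+\otimes\tE\Rot$ is a sum of spectra induced from the normalisers of reflections. So for $n\geq1$ and $i>d+1$, the group $\pi_iY^{G_n}$ is generated by transfers from Klein four-subgroups $K$.

The map $\sR$ is induced by the equivariant map $X^\mu\to\Phi^\mu X$. It therefore takes a transfer from $K$ to a transfer from $K/\mu$, which is a reflection subgroup of $G_{n-1}$. It also kills transfers from any reflection subgroup $H$, because $\Phi^\mu$ vanishes on spectra induced from $H$. Thus
\[
\sR^2\colon\pi_iY^{G_n}\longrightarrow\pi_iY^{G_{n-2}}
\]
is zero for $n\geq2$ and $i>d+1$. It follows that $\zeta\TRR(X)=\lim_\sR Y^{G_n}$ is $(d+1)$-truncated, and so is $\zeta\TCR(X)$.

For the converse, regard $X_\infty=\lim_\sR X^{\mu_{2^n}}$ as a spectrum for $V\cong G_{n+1}/\mu_{2^n}$. Lemma~\ref{lem:euler} gives
\[
Z_V(X_\infty)\simeq\lim_nZ_{G_{n+1}}(X)\simeq Z_V(X).
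\]
On the other hand, $Z_V(X_\infty)$ is the fibre of
\[
\zeta(X_\infty^\mu)\longrightarrow Z_C(X_\infty)^{h\mu}\times Z_{C'}(X_\infty)^{h\mu}.
\]
The three $C_2$-spectra $X_\infty^\mu$, $X_\infty|_C$ and $X_\infty|_{C'}$ are all equivalent to $\TRR(X)$. So $Z_V(X)$ is bounded above if $\zeta\TRR(X)$ is.
\end{proof}

\subsection{The Segal Conjecture for Regular Rings}

Let $R$ be an $\mathbf E_1$-ring and let $NR$ be its norm to $C_2$. An $NR$-module $M$ consists of an $R\otimes R$-module $M^e$ with compatible involution, an $R$-module $\Phi M$, and a linear map $\Phi M\to(M^e)^{tC_2}$. We use three constructions.
\begin{itemize}
\item The Borel completion $M^b$ has $\Phi M^b=(M^e)^{tC_2}$.
\item The module $M\langle s\rangle$ has underlying module $M^e$ and $\Phi M\langle s\rangle=\tau_{\geq-s}(M^e)^{tC_2}$. So $\zeta M\langle s\rangle$ is $(-s-2)$-truncated. This is defined when $R$ is connective.
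\item For an $R$-module $L$, the module $\iota L$ has underlying spectrum $0$ and $\Phi\iota L=L$.
\end{itemize}
There is a fibre sequence $\iota\zeta M\to M\to M^b$.

For a right $NR$-module $M$ and a left $NR$-module $M'$ define
\[
E_R(M,M')=N_C^VM\otimes_{N_e^VR}N_{C'}^VM',\qquad Z_R(M,M')=Z_V\big(E_R(M,M')\big).
\]
If $R$ has a genuine anti-involution, the multiplicative double coset formula of \cite{AKGH21} states that $\THR(R)|_V\simeq E_R(R,R)$. The symmetric Poincar\'e structure corresponds to the Borel involution $R^b$. The geometric fixed points of $E=E_R(M,M')$ are
\begin{equation}\label{eq:phi}
\begin{aligned}
\Phi^eE&=(M^e\otimes M^e)\otimes_{R^{\otimes4}}(M'^e\otimes M'^e),&\qquad \Phi^\mu E&=M^e\otimes_{R\otimes R}M'^e,\\
\Phi^CE&=(\Phi M\otimes\Phi M)\otimes_{R\otimes R}M'^e,& \Phi^VE&=\Phi M\otimes_R\Phi M',\\
\Phi^{C'}E&=M^e\otimes_{R\otimes R}(\Phi M'\otimes\Phi M').
\end{aligned}
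\end{equation}

\begin{lem}\label{lem:formal}
The following statements hold, as do their mirror images.
\begin{enumerate}
\item The functor $Z_R$ is exact in $M$, and $Z_R(S^\sigma\otimes M,M')\simeq Z_R(M,M')$.
\item If $M$ is restricted along a ring map $R\to A$, then $Z_R(M,M')\simeq Z_A(M,NA\otimes_{NR}M')$.
\item $Z_R(M,\iota L)\simeq\zeta(M\otimes_{NR}NL)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a cofibre sequence $M_1\to M_2\to M_3$, the module $N_C^VM_2$ has a filtration with layers $N_C^VM_1$, a module induced from $C$, and $N_C^VM_3$ \cite[Appendix A]{HHR16}. The middle layer stays induced after tensoring, so $Z_V$ kills it. Also, $N_C^VS^\sigma$ is the sphere of a representation without non-zero fixed vectors, so the cofibre of $S^0\to N_C^VS^\sigma$ is finitely built from induced cells.

(2) The functor $N_{C'}^V$ is symmetric monoidal and preserves geometric realisations.

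(3) By \eqref{eq:phi}, the geometric fixed points of $E_R(M,\iota L)$ vanish at subgroups not containing $C'$. So $Z_V(E)\simeq\zeta(\Phi^{C'}E)$, and the $V/C'$-spectrum $\Phi^{C'}E$ is $M\otimes_{NR}NL$.
\end{proof}

For the rest of this subsection $R$ is regular. Write $A=\pi_0R/2\cong k[[u_1,\dots,u_d]]$. The discrete rings $\pi_0R$, $A$ and $k$ are regular too. Finitely generated $A$-modules have free resolutions of length at most $d$, and $A$ is perfect over $R$. Hence finitely generated discrete torsion $R$-modules are perfect. Moreover there is a constant $c$ with the following property: if $L$ is $a$-truncated, $L'$ is $a'$-truncated, and one of them is torsion, then $L\otimes_RL'$ is $(a+a'+c)$-truncated.

Call $M$ \emph{tame} if $M^e$ is bounded above or is the tensor product of $R$ with a finite spectrum.

\begin{lem}\label{lem:compare}
\leavevmode
\begin{enumerate}
\item The spectrum $M^b\otimes_{NR}NL$ is Borel if $L$ is perfect. It is also Borel if $M$ is tame and $L$ is torsion and bounded above.
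\item Let $M$ and $M'$ be tame, with $\zeta M$ and $\zeta M'$ torsion and bounded above. Then there is a fibre sequence
\[
\zeta M\otimes_R\zeta M'\longrightarrow Z_R(M,M')\longrightarrow Z_R(M^b,M'^b).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{lem:formal} the functor $L\mapsto\zeta(M^b\otimes_{NR}NL)$ is exact. It vanishes on $R$, hence on perfect modules.

The Tate construction commutes with filtered colimits of uniformly bounded above spectra. If $M$ is tame and $L$ ranges over the $a$-truncated torsion modules, then the spectra $M^e\otimes_{R\otimes R}(L\otimes L)$ are uniformly bounded above. So the functor commutes with filtered colimits of such modules. A discrete torsion module is a filtered colimit of finitely generated ones, which are perfect. By exactness the functor vanishes on bounded torsion modules. Finally, $L=\colim_j\tau_{\geq-j}L$.

(2) For tame $M$ and $L$ as in (1), part (1) gives
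\[
Z_R(M,\iota L)\simeq\zeta(\iota\zeta M\otimes_{NR}NL)\simeq\zeta M\otimes_RL.
\]
So the fibre of $Z_R(M,M')\to Z_R(M,M'^b)$ is $\zeta M\otimes_R\zeta M'$. By the mirror statement, the fibre of $Z_R(M,M'^b)\to Z_R(M^b,M'^b)$ is $\zeta M\otimes_R\zeta(M'^b)=0$.
\end{proof}

Let $J$ be the kernel of the multiplication map $\pi_0R\otimes\pi_0R\to A$. Call a Borel $NR$-module \emph{small} if the sum of its underlying homotopy groups is finitely generated and is killed by a power of $J$.

Every small module is finitely built from $A^b$. Indeed, the Postnikov and $J$-adic filtrations reduce us to a finitely generated $A$-module with a linear involution $\tau$. Since $(1+\tau)^2=0$, we may assume that $\tau=1$. Then we take a finite free resolution.

\begin{lem}\label{lem:devissage}
Let $A'$ be $A$ or $k$, and suppose that $Z_{A'}(A'^b,A'^b)=0$. Then $Z_R(A'^b,U)=0$ for $U=R^b$ and for $U=A^b$.
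\end{lem}

\begin{proof}
We have $Z_R(A'^b,U)\simeq Z_{A'}(A'^b,NA'\otimes_{NR}U)$. Since $A'$ is perfect over $R$, the second argument is Borel by Lemma~\ref{lem:compare}(1). Its underlying module is $A'\otimes_RA'$ or $A'\otimes_RA\otimes_RA'$, which is perfect as a left $A'$-module. As $\pi_0R$ is central in $\pi_*R$, its left and right actions agree on the $E^2$-page of the K\"unneth spectral sequence. Applying this once or twice shows that the module is small over $A'$. So it is finitely built from $A'^b$.
\end{proof}

\begin{prop}\label{prop:base}
We have $Z_A(A^b,A^b)=0$. Consequently $Z_R(U,U')=0$ whenever $U$ is small and $U'$ is either small or $R^b$.
\end{prop}

\begin{proof}
The second statement follows from the first and Lemma~\ref{lem:devissage}.

As $A$ has characteristic $2$, we have $S^{\sigma-1}\otimes A^b\simeq A^b$. By Lemma~\ref{lem:formal}(1), $Z_A(A^b,A^b)$ is equivalent to its own desuspension, so it suffices to show that it is bounded above. For an $A$-module $L$ let $\underline L=L\langle0\rangle$ be the Eilenberg--MacLane spectrum of the constant Mackey functor. By Lemma~\ref{lem:compare}(2) it suffices to show that
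\[
Z=Z_A(\underline A,\underline A)\simeq Z_V(\THR(\underline A))
\]
is bounded above.

Suppose first that $A=k$. Dotto, Moi and Patchkoria prove that $\TRR(\underline k)$ is the Eilenberg--MacLane spectrum of the constant Mackey functor $W(k)$ \cite[proof of Theorem D]{DMP24}. So $\zeta\TRR(\underline k)$ is bounded above, and our Theorem~\ref{thm:D} applies. Thus $Z_k(k^b,k^b)=0$.

In general, $L\mapsto Z_A(\underline L,\underline A)$ extends to an exact functor on $\Perf(A)$. So $Z$ is an $A$-module and $k\otimes_AZ\simeq Z_A(\underline k,\underline A)$. By the case of fields and Lemma~\ref{lem:devissage}, $Z_A(k^b,A^b)=0$. By Lemma~\ref{lem:compare}(2), $k\otimes_AZ$ is therefore bounded above. By the derived Nakayama lemma it remains to show that $Z$ is $u_i$-complete for each $i$.

The action of $u_i$ on $Z$ is induced by multiplication by $N_C^V(u_i)$ on the commutative ring $E=E_A(\underline A,\underline A)$. Each $\Phi^HE$ is either $\THH(A)$ or $\tau_{\geq0}A^{tC_2}\otimes_A\tau_{\geq0}A^{tC_2}$. In the first case $\pi_0=A$, and the homotopy groups are finitely generated by \cite{DM17}. In the second case the homotopy ring is polynomial on two classes of degree one over $A\otimes_{A^2}A$, where $A^2$ is the subring of squares. In both cases $\pi_0$ is a complete Noetherian local ring. Mapping $A$ to $k$ shows that $N_C^V(u_i)$ lies in its maximal ideal. Hence the tower of multiplications by $N_C^V(u_i)$ has limit zero on each $\Phi^HE$. These spectra are connective, so the tower has limit zero on $E$, and hence on $Z=Z_V(E)$.
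\end{proof}

\begin{thm}\label{thm:segal}
For $R$ and $F$ as in Theorem~\ref{thm:C}, we have $F\otimes Z_V(\THR(R^b))=0$.
\end{thm}

\begin{proof}
Put $U=F\otimes R^b$. By exactness, $Z_R(U,U)\simeq F\otimes F\otimes Z_V(\THR(R^b))$. Since $F$ is a retract of $F\otimes F^\vee\otimes F$, it suffices to show that $Z_R(U,U)=0$. Fix $s\geq0$ and put
\[
M_j=(\tau_{\leq j}U)\langle s\rangle,\qquad M_\infty=\lim_jM_j,\qquad M'=U\langle s\rangle,
\]
where the Postnikov truncation is taken in Borel modules. Then $M_\infty^b=U$, and the spectra $\zeta M_j$, $\zeta M_\infty$ and $\zeta M'$ are $(-s-2)$-truncated.

The modules $\Phi M_j$, $\Phi M_\infty$ and $\Phi M'$ are uniformly bounded below, and we claim that their homotopy groups are finitely generated and torsion. For $\Phi M_j$, note that $\tau_{\leq j}U$ is small, and that each $\pi_iA^{tC_2}$ is $A$ with the action through squaring, which is a finite module. For $\Phi M'$ this is the hypothesis. The module $\Phi M_\infty=\lim\Phi M_j$ is $(-s-1)$-connective, and the bound on $\zeta M_\infty$ shows that its homotopy groups inject into those of $U^{tC_2}$. This proves the claim.

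All of these modules are therefore almost perfect \cite[Proposition 7.2.4.17]{HA}. So tensoring with them commutes with limits of uniformly bounded below towers. We deduce that
\[
E_R(M_\infty,M')\simeq\lim_jE_R(M_j,M')
\]
by checking the five terms in \eqref{eq:phi}. For $e$, $\mu$ and $C'$, only $M_j^e$ varies, and the tower converges by connectivity. For $V$, we use that $\Phi M'$ is almost perfect. For $C$, the tower is $F\otimes\Phi M_j\otimes_R\Phi M_j$. We take the limit in one variable at a time, using that $\Phi M_j$ and $\Phi M_\infty$ are almost perfect.

By Proposition~\ref{prop:base}, $Z_R(M_j^b,U)=0$. By Lemma~\ref{lem:compare}(2), each $Z_R(M_j,M')$ is then $(c-2s-4)$-truncated, and so is the limit $Z_R(M_\infty,M')$. Applying the lemma once more, $Z_R(U,U)$ is $(c-2s-3)$-truncated. Since $s$ was arbitrary, it vanishes.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

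\begin{lem}\label{lem:gwtcr}
If $R$ is regular, then $\zeta\GW(R)/2\to\zeta\TCR(R)/2$ is an equivalence.
\end{lem}

\begin{proof}
Put $B=\pi_0R$. By Corollary~\ref{cor:dgm} we must show that $\zeta\mathcal G(B)/2=0$, and we may assume that $B$ is a subring of $\bZ_{(2)}$ or a perfect field of characteristic $2$. These rings have the homotopy limit property by \cite[\S3.1]{CDHIII}, so $\zeta\GW(B)/2=0$. Theorems~\ref{thm:segal} and~\ref{thm:D} give $\zeta\TCR(B)/2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Theorems~\ref{thm:segal} and~\ref{thm:D}, $F\otimes\zeta\TCR(R)=0$. Now apply Lemma~\ref{lem:gwtcr}.
\end{proof}

We use the following standard facts below. Let $R$ be a complex oriented $\mathbf E_\infty$-ring whose $2$-series is not a zero divisor. Then $\pi_*R^{tC_2}=\pi_*R((t))/[2](t)$ with $|t|=-2$. The Frobenius $\varphi$ and the canonical map $R\to R^{tC_2}$ both give complex orientations of $R^{tC_2}$. Hence the two images of the invariant ideal $(2,v_1,\dots,v_i)$ generate the same ideal.

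\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{The connective covers.} The ring $R=\tau_{\geq0}E_n$ has homotopy $B[u]$, where $B=W(k)[[u_1,\dots,u_{n-1}]]$ has maximal ideal $\mathfrak m$. So $R$ is regular. Put $x=ut$. Then
\[
\pi_*R^{tC_2}=\mathcal O[t^{\pm1}],\qquad \mathcal O=B[[x]]/g(x),
\]
where $g(x)=[2](t)/t$. Modulo $\mathfrak m$, the series $g$ is a unit times $x^{2^n-1}$. By naturality for $R\to B$, we have $\varphi(b)=b^2$ in $\mathcal O/x=B/2$.

Let $\mathfrak p\subset\mathcal O$ be a prime containing $\varphi(\mathfrak m)$. By invariance of $(2,v_1,\dots,v_{n-1})$, it contains $2$ and each $u_ix^{2^i-1}$. If $x\notin\mathfrak p$, then $\mathfrak p\supset\mathfrak m$, and the equation $g=0$ gives a contradiction. So $x\in\mathfrak p$. Then $u_i^2\in\mathfrak p$ for all $i$, so $\mathfrak p$ is the maximal ideal. Thus $\mathcal O/\varphi(\mathfrak m)\mathcal O$ is Artinian. Since $k$ is perfect and both rings are complete, $\varphi\colon B\to\mathcal O$ is finite. Theorem~\ref{thm:C} now applies with $F=\bS/2$.

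The rings $\mathrm{ku}$ and $\mathrm{ko}$ are regular, because $\bZ=\mathrm{ku}/\beta$ and $\mathrm{ku}\simeq\mathrm{ko}\otimes C\eta$. We have $\pi_*\mathrm{ku}^{tC_2}=\bZ_2[t^{\pm1}]$, and $\mathrm{ko}^{tC_2}\simeq\prod_{i\in\bZ}\Sigma^{4i}H\bZ_2$ by \cite{DM84}. Theorem~\ref{thm:C} applies again.

\emph{Localisation.} Let $R$ be one of these three connective rings, $R'$ its periodic version and $B=\pi_0R$. The kernel $\mathcal N$ of $\Perf(R)\to\Perf(R')$ consists of the modules whose total homotopy is finitely generated over $B$. It has a bounded $t$-structure with Noetherian heart, so $\K_{-1}(\mathcal N)=0$ by \cite{AGH19}. Hence $\Perf(R')$ is the Verdier quotient, without idempotent completion.

To obtain a Poincar\'e--Verdier sequence for the symmetric structures, we must show that $R'\otimes_RR^{tC_2}\to R'^{tC_2}$ is an equivalence. The cofibre of $R\to R'$ is $\tau_{<0}R'$. Its Tate construction is the colimit of the modules $(\tau_{[-j,-1]}R')^{tC_2}$. These are finitely built from modules on which $R$ acts through $B$, so $R'\otimes_R-$ kills them. Since $R'^{tC_2}$ is already an $R'$-module, the claim follows. It remains to prove that $\zeta\GW(\mathcal N)/2=0$.

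\emph{D\'evissage.} The $B$-module $\map_R(B,R)$ is a shift of $B$. So restriction is a Poincar\'e functor $\Perf(B)\to\mathcal N$, for a shift of the symmetric structure on the source. It is $t$-exact and an equivalence on hearts, so it induces an equivalence on $\K$-theory \cite{Bar15}. Theorem~\ref{thm:C} applies to $B$, so it suffices to show that the functor induces an equivalence on $\LL$-theory.

Let $\mathcal D$ be $\Perf(B)$ or $\mathcal N$. Let $\mathcal D^p$ consist of the objects whose homotopy groups are supported in codimension at least $p$. This is a finite filtration, preserved by the duality. The quotient $\mathcal D^p/\mathcal D^{p+1}$ has a bounded $t$-structure whose heart is the Serre quotient of the hearts.

The Poincar\'e structure on this quotient is again symmetric. Indeed, its value at an $a$-connective object $y$ is the filtered colimit of $\map(y',\rD y')^{hC_2}$ over the maps $y'\to y$ with cofibre in $\mathcal D^{p+1}$. The $a$-connective $y'$ are cofinal. For these the spectra $\map(y',\rD y')$ are uniformly bounded above, so the colimit commutes with homotopy fixed points.

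Let $L$ be a finitely generated $B$-module supported in codimension at least $p$. Then $\mathrm{Ext}^i_B(L,B)$ vanishes for $i<p$, and it is supported in codimension at least $i$. So after a shift, the duality on $\mathcal D^p/\mathcal D^{p+1}$ preserves the heart. In this situation the symmetric $\LL$-groups vanish in odd degrees, and in even degrees they are the symmetric and skew-symmetric Witt groups of the heart \cite[\S1.3]{CDHIII}. Our functor identifies the hearts with their dualities. So it is an $\LL$-theory equivalence on each quotient, and hence on $\mathcal D$.
\end{proof}

For Theorem~\ref{thm:B} we need one more lemma.

\begin{lem}\label{lem:k1}
For a real cyclotomic spectrum $X$, the spectrum $T(X)$ is $K(1)$-acyclic if and only if $X^\phi$ is.
\end{lem}

\begin{proof}
Write $L$ for $K(1)$-localisation at $2$ and put $Y=X^\phi$. The norm $L(Y_{h\mu})\to(LY)^{h\mu}$ is an equivalence \cite{HS96}, and it factors through $L(Y^\mu)$. So $L(Y^\mu)$ is the sum of $L(Y_{h\mu})$ and the fibre of $L(Y^\mu)\to(LY)^{h\mu}$. On this fibre $f$ vanishes and $r$ is an equivalence. Hence $LT(X)\simeq L(Y_{h\mu})$.

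If $Y$ is acyclic then so is $Y_{h\mu}$. Conversely, put $Y'=\mathrm{KU}/2\otimes Y$ and suppose that $Y'_{h\mu}=0$. The Thom isomorphism gives $(S^{2\sigma}\otimes Y')_{h\mu}=0$, and so $(S(2\sigma)_+\otimes Y')_{h\mu}=0$. The last spectrum is the cofibre of $1-\tau$ on $Y'$, where $\tau$ generates $\mu$. But $1-\tau$ acts nilpotently on $\pi_*Y'$, because these groups are killed by $4$. So $Y'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $R_1=\tmf_1(3)$ and $\Lambda_1=R_1^{tC_2}$. Recall that $\pi_*R_1=\bZ[\frac13][a_1,a_3]$, with $v_1\equiv a_1$ modulo $2$ and $v_2\equiv a_3$ modulo $(2,a_1)$. There is an $\mathbf E_\infty$-map $\tmf\to R_1$, and $2$-locally $R_1\simeq\tmf\otimes DA(1)$ as $\tmf$-modules, for a finite spectrum $DA(1)$ of type $0$ \cite{Mat16}. So both rings are regular.

With $x=a_1t$ and $y=a_3t^3$, the ring $\pi_0\Lambda_1$ is the quotient of $\bZ[\frac13][[x,y]]$ by $[2](t)/t$. Modulo $(2,x)$ this series is a unit times $y$. Hence $\pi_*\Lambda_1$ has no $2$-torsion, and
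\begin{equation}\label{eq:tate}
\pi_*\Lambda_1/2=\bF_2[[x]][t^{\pm1}].
\end{equation}
It follows that $\Lambda_1\otimes\bS/(2,v_1^4)$ has finite homotopy groups. By the thick subcategory theorem, $F\otimes R^{tC_2}$ has finite homotopy groups for both rings $R$ and all $F$ of type at least $2$. Theorem~\ref{thm:C} gives the last assertion.

Now let $R$ be either ring, and suppose that \eqref{eq:hlp} is a $K(1)$-local equivalence. By Lemma~\ref{lem:gwtcr}, $\zeta\TCR(R)$ is $K(1)$-acyclic. We derive a contradiction in three steps.

\emph{Step 1: comparison with a completed tensor product.} The modules $R\langle0\rangle$ and $M_j=(\tau_{\leq j}R)\langle0\rangle$ are rings with genuine anti-involution. Put $X_0=\THR(R\langle0\rangle)$ and $\widehat X=\lim_j\THR(M_j)$. All geometric fixed points in this tower are connective, so $\widehat X$ is a real cyclotomic spectrum. The maps
\[
\THR(R^b)\longleftarrow X_0\longrightarrow\widehat X
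\]
are equivalences on underlying spectra. On $(-)^\phi$, the second one is the map of $\mathbf E_\infty$-rings
\[
P_0=\tau_{\geq0}R^{tC_2}\otimes_R\tau_{\geq0}R^{tC_2}\longrightarrow\widehat P=\lim_j\,\Phi M_j\otimes_{\tau_{\leq j}R}\Phi M_j .
\]

By connectivity, $\widehat X|_V\simeq\lim_jE_R(M_j,M_j)$. By Proposition~\ref{prop:base} and Lemma~\ref{lem:compare}(2), the spectra $Z_R(M_j/2,M_j/2)$ are uniformly bounded above. Hence $Z_V(\widehat X)\otimes\bS/2\otimes\bS/2$ is bounded above. By Theorem~\ref{thm:D}, $\zeta\TCR(\widehat X)$ is $K(1)$-acyclic.

By Lemma~\ref{lem:dmp}, both $T(\THR(R^b))$ and $T(\widehat X)$ therefore map to $\TC(R)^{tC_2}$ by $K(1)$-local equivalences. The map $X_0^\phi\to\THR(R^b)^\phi$ is a $K(1)$-local equivalence, because $\tau_{<0}R^{tC_2}$ is $K(1)$-acyclic. Applying Lemma~\ref{lem:k1} to the cofibres of the two maps out of $X_0$, we conclude that $P_0\to\widehat P$ is a $K(1)$-local equivalence.

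\emph{Step 2: a divisibility relation in $\widehat P$.} The bundle $8\sigma$ over $BC_2$ has a string structure. The string orientation of $\tmf$ \cite[Chapter 10]{DFHH14} therefore gives a unit $e\in\pi_{-8}\tmf^{tC_2}$. Let $\xi=c_4e\in\pi_0R^{tC_2}$, where $c_4\in\pi_8\tmf$ acts through the canonical map. Since $c_4\equiv a_1^4$ modulo $2$, the image of $\xi$ in $\bF_2[[x]]$ is a unit times $x^4$.

The rings $\Phi M_j$ and $\Phi M_j\otimes_{\tau_{\leq j}R}\Phi M_j$ have finite homotopy groups, so $\pi_0$ commutes with their limits. The element $\xi$ is nilpotent in each $\pi_0\Phi M_j$. Hence any sequence $\epsilon_i\in\{0,1\}$ defines an element $\alpha=\sum\epsilon_i\xi^i\in\pi_0R^{tC_2}$. Let subscripts $1$ and $2$ denote the images of an element under the two inclusions into the tensor product. In $\pi_0\widehat P$ we have
\[
\alpha_1-\alpha_2=(\xi_1-\xi_2)\sum_i\epsilon_i\sum_{a+b=i-1}\xi_1^a\xi_2^b ,
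\]
and the series converges. Thus the $P_0$-module
\[
W=P_0[(\alpha_1-\alpha_2)^{-1}]/(\xi_1-\xi_2)
\]
satisfies $W\otimes_{P_0}\widehat P=0$. By Step 1, $W$ is $K(1)$-acyclic. Then so is $W\otimes_{P_0}P_1$, where $P_1=\Lambda_1\otimes_{R_1}\Lambda_1$. In other words,
\begin{equation}\label{eq:invertible}
\xi_1-\xi_2\ \text{ acts invertibly on }\ \pi_*\big(P_1/2[\varphi(a_1)^{-1}]\big)[(\alpha_1-\alpha_2)^{-1}].
\end{equation}

\emph{Step 3: the relation fails in $P_1$.} We have $(2,\varphi(a_1))=(2,a_1)$ in $\pi_*\Lambda_1$. So inverting $\varphi(a_1)$ in \eqref{eq:tate} gives $K[t^{\pm1}]$, where $K=\bF_2((x))$. Put $\Gamma=\bF_2[a_1^{\pm1},a_3]$, acting on $K[t^{\pm1}]$ through $\varphi$. The K\"unneth spectral sequence for $P_1/2[\varphi(a_1)^{-1}]$ has $E^2$-page $\mathrm{Tor}^\Gamma(K[t^{\pm1}],K[t^{\pm1}])$. The graded ring $\Gamma$ has global dimension one and everything is in even degrees. So the even homotopy of $P_1/2[\varphi(a_1)^{-1}]$ is
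\[
K[t^{\pm1}]\otimes_\Gamma K[t^{\pm1}].
\]

Choose a countable subfield $K_0\subset K$ which contains $\xi$ and for which $K_0[t^{\pm1}]$ contains $\varphi(\Gamma)$. The uncountably many sequences $(\epsilon_i)$ give distinct elements $\alpha\in K$, so we may choose $\alpha$ transcendental over $K_0$. There are then two $K_0$-embeddings of $K$ into an algebraically closed field $\Omega$ which differ on $\alpha$. They define a ring map
\[
K[t^{\pm1}]\otimes_\Gamma K[t^{\pm1}]\longrightarrow\Omega[t^{\pm1}]
\]
that kills $\xi_1-\xi_2$ and inverts $\alpha_1-\alpha_2$. This contradicts \eqref{eq:invertible}.
\end{proof}

\appendix

\section{Functoriality of Real Topological Hochschild Homology}\label{app}

We prove Proposition~\ref{prop:thr}. Let $\mathcal R$ be the category obtained from flat orthogonal ring spectra with anti-involution by inverting the genuine $C_2$-equivalences \cite{DMPR21}. The dihedral bar construction is a functor $\THR$ from $\mathcal R$ to real cyclotomic spectra \cite[\S1]{DMP24}, and its underlying cyclotomic spectrum is the usual $\THH$ \cite{DMPSW19}.

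Each $R\in\mathcal R$ is an $NR$-module. So $\Phi R$ is an $R$-module with a linear map to $R^{tC_2}$. These data define a Poincar\'e structure $\QF_R$ on $\Perf(R)$ \cite[\S3.2]{CDHI}, and the unit makes $R$ a Poincar\'e object.

\begin{lem}
This construction identifies $\mathcal R$ with the category $\mathcal R'$ of idempotent complete Poincar\'e categories equipped with a Poincar\'e object that is a thick generator.
\end{lem}

\begin{proof}
We use the Schwede--Shipley theorem and the classification of Poincar\'e structures on module categories and of functors between them \cite[\S\S3.1--3.4]{CDHI}. These identify $\mathcal R'$ with the category of the following data: a ring $R$ with Borel anti-involution, an $R$-module $\Lambda$, a linear map $\Lambda\to R^{tC_2}$, and a lift of the unit to $\Lambda$.

Both $\mathcal R$ and $\mathcal R'$ have forgetful functors to genuine $C_2$-spectra. These are conservative, preserve geometric realisations, and commute with our functor. By the description just given, the free object of $\mathcal R'$ on $Y$ has the tensor algebra $R=\bigoplus_j(Y^e)^{\otimes j}$ as its ring, and $\Lambda=R\otimes(\bS\oplus\Phi Y)$.

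The free object of $\mathcal R$ on $Y$ is $\bigoplus_jY^{\otimes j}$, with the involution that reverses the factors. Its summands in degrees $2j$ and $2j+1$ are $N((Y^e)^{\otimes j})$ and $N((Y^e)^{\otimes j})\otimes Y$. So its geometric fixed points are $R\otimes(\bS\oplus\Phi Y)$ as well. Our functor thus preserves free objects, and it is an equivalence by \cite[Corollary 4.7.3.16]{HA}.
\end{proof}

Let $\mathcal I\subset\mathcal R_{/\bS}$ be the full subcategory of projections $R\times\bS\to\bS$. Let $p\colon\mathcal I\to\Catp$ take the fibre of the corresponding Poincar\'e functor, so that $p(R\times\bS)=(\Perf(R),\QF_R)$. Since $\Catp$ is semiadditive, a map from $R\times\bS$ to $R'\times\bS$ in $\mathcal I$ consists of a Poincar\'e functor $g\colon\Perf(R)\to\Perf(R')$, a Poincar\'e object $y$, and an isometry $g(R)\oplus y\simeq R'$.

Let $G$ be a functor from $\mathcal R$ to a cocomplete stable category. Define $\overline G$ on $\mathcal I$ as the fibre of $G(R\times\bS)\to G(\bS)$. Define $G^\sharp(\C,\QF)$ as the value of the left Kan extension $p_!\overline G$ at the idempotent completion of $(\C,\QF)$.

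\begin{lem}\label{lem:kan}
This Kan extension exists. Suppose that $G$ is restricted from a functor on $\Catp$ which preserves finite products and filtered unions of full Poincar\'e subcategories, and which inverts idempotent completion. Then the counit $G^\sharp\to G$ is an equivalence.
\end{lem}

\begin{proof}
Let $\C$ be idempotent complete. In the comma category of pairs $(R,g\colon\Perf(R)\to\C)$, consider those with $g$ fully faithful. They form a small category $\mathcal J(\C)$, whose objects are the Poincar\'e objects of $\C$ and whose morphisms are inclusions of orthogonal summands. By our description of maps in $\mathcal I$, this subcategory is reflective, with reflection $(R,g)\mapsto\End(g(R))$. So it is cofinal, and the Kan extension exists.

Now let $G$ be as in the statement, and write $\C_x$ for the thick subcategory generated by $x$. Then $G^\sharp(\C)=\colim_{x\in\mathcal J(\C)}G(\C_x)$. Every object $y$ is a summand of the Poincar\'e object $y\oplus\rD y$. So $\C$ is the filtered union of the $\C_z$, and we may assume that $\C$ is generated by a Poincar\'e object $z$. The natural maps $x\to x\oplus z\leftarrow z$ give
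\[
G(\C_z)\xrightarrow{\ a\ }\colim_xG(\C_x)\xrightarrow{\ b\ }\colim_xG(\C_{x\oplus z})\xrightarrow{\ b'\ }\colim_xG(\C_x),
\]
where $b'b$ is the identity. The third diagram is constant with value $G(\C)$, and $\mathcal J(\C)$ has an initial object. So $ba$ is an equivalence. Hence $b$ is an equivalence, and it is the counit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thr}]
Define $\THR$ on $\Catp$ to be $\THR^\sharp$. By \cite[Theorem A and \S1.2]{DMP24}, there is a natural equivalence of genuine $\mu$-spectra
\[
\THR(R)^\phi\simeq R\otimes_{NR}N(\Phi R)
\]
for $R\in\mathcal R$. Under it, $f$ and $r$ are the maps from the fixed points to the underlying spectrum and to the geometric fixed points, both identified with $\Phi R\otimes_R\Phi R$.

For perfect $y$ we have $\QF_R(\rD y)\simeq(R\otimes_{NR}Ny)^{C_2}$, and $\beta$ and $\lambda$ are the corresponding two maps. Taking the colimit over $y\to\Phi R$ gives natural equivalences $\THR^\phi\simeq P$ and $T(\THR)\simeq T$ on $\mathcal R$.

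The functors $\THH$ and $P$ satisfy the hypotheses of Lemma~\ref{lem:kan}. So does $T$, by its filtration. The operations $(-)^\phi$, $T(-)$ and passage to the underlying cyclotomic spectrum preserve colimits, so they commute with $(-)^\sharp$. This proves the three identifications on $\Catp$. It also shows that the natural map
\[
\THR(R)\simeq\overline{\THR}(R\times\bS)\longrightarrow\THR^\sharp(\Perf(R),\QF_R)
\]
is an equivalence, since it is one on $(-)^e$ and $(-)^\phi$.

Finally, $P(\Hyp\C)=0$. The reflection interchanges the two summands of $\THH(\C)\oplus\THH(\C^{\mathrm{op}})$: this is visible in the dihedral bar construction of $R\times R^{\mathrm{op}}$, and the general case follows by filtered unions. So the map from $\THR(\Hyp\C)$ to the spectrum coinduced from $\THH(\C)$ is an equivalence on $(-)^e$ and $(-)^\phi$. Induction and coinduction agree here, which completes the proof.
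\end{proof}

\end{document}
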